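\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calZ}{\mathcal{Z}}

\begin{document}

\title{{\bf Almost All Dense Linear Systems are Hard to Test}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\calL$ be a system of $k$ linear forms in $\rho$ variables over $\F_2$. A function $f:\F_2^n\to\{0,1\}$ is {\em $\calL$-free} if no substitution of vectors for the variables puts all $k$ forms in the support of $f$. Every such property is testable with a number of queries that depends only on the distance parameter $\eps$. When $\calL$ describes a single equation, such as that of a triangle, this number is polynomial in $1/\eps$ (Fox and Lov\'asz; Fox, Lov\'asz, and Sauermann).

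We show that for general systems the typical behavior is the opposite. There is an absolute constant $K_0$ such that for every $K\ge K_0$ and almost every system of $\lfloor K\rho\rfloor$ forms in $\rho$ variables, testing $\calL$-freeness requires super-polynomially many queries in $1/\eps$. The bound holds for all testers, including adaptive ones with two-sided error. In particular, the arithmetic removal lemma of such a system is not polynomial. These systems satisfy no linear relation of length $o(\rho)$, so their hardness is not due to any small subsystem. The result follows from a deterministic criterion for hardness, which is proved by a construction that regenerates more of a certain resource than it consumes.
\end{abstract}

\section{Introduction}

A {\em tester} for a property of functions is a randomized algorithm that queries an input function, accepts with probability at least $2/3$ if the function has the property, and rejects with probability at least $2/3$ if it is {\em $\eps$-far} from it, that is, if at least an $\eps$-fraction of its values must be changed to obtain the property~\cite{RS,GGR}. Once the number of queries is known to depend only on $\eps$, the next question is whether the dependence is polynomial. For the property of excluding a fixed subgraph $H$, the answer is positive exactly when $H$ is bipartite. This was shown by Alon~\cite{Alon} for one-sided error and by Alon and Shapira~\cite{AS} for two-sided error. Their lower bounds rest on Behrend's progression-free sets of integers~\cite{Behrend}.

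The algebraic counterparts of graph properties are the linear-invariant properties of Kaufman and Sudan~\cite{KS}. Among these, the role of subgraph-freeness is played by freeness of solutions to a system of linear equations. Such properties are always testable, by the removal lemmas of Green~\cite{Green}, Shapira~\cite{Shapira}, and Kr\'al', Serra, and Vena~\cite{KSV} (see also~\cite{BCSX,TZ}). As Haviv and Xie~\cite{HX} point out, this leaves open which of them have polynomial query complexity. That question is the subject of this paper.

\subsection{Testing Freeness of Linear Systems}

A {\em system} is a list $\calL=(L_1,\ldots,L_k)$ of distinct nonzero vectors spanning $V=\F_2^\rho$. We think of them as linear forms in $\rho$ variables. A substitution of vectors of $\F_2^n$ for the variables is then a linear map $x:V\to\F_2^n$. Such a map is a {\em copy} of $\calL$ in a function $f:\F_2^n\to\{0,1\}$ if $f(x(L_i))=1$ for all $i$, and $f$ is {\em $\calL$-free} if it has no copies. In the {\em multiple-function variant} the input consists of $k$ functions, and a copy has to satisfy $f_i(x(L_i))=1$ for all $i$. Triangle-freeness corresponds to the system $(e_1,e_2,e_1+e_2)$, and $k$-cycle-freeness to the single equation $x_1+\cdots+x_k=0$.

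We call a testing problem {\em hard} if for every $C$ and every sufficiently small $\eps$ there is an $n$ for which every tester makes at least $1/\eps^C$ queries. Testers may be adaptive and may have two-sided error.

\subsection{Earlier Work}

The search for hard systems began with triangles. Bhattacharyya and Xie~\cite{BX} and Fu and Kleinberg~\cite{FK} proved polynomial lower bounds for the canonical tester, which samples random substitutions. Haviv and Xie~\cite{HX} extended these bounds to $k$-cycles, and showed that the failure of certain sunflower conjectures would give a super-polynomial bound.

The polynomial method~\cite{CLP,EG,BCC} closed this route. The relevant sunflower conjectures turned out to be true (see~\cite{NS}, and~\cite{BHL} for any number of petals). Fox and Lov\'asz~\cite{FL}, using~\cite{KSS}, showed that the canonical tester for triangles over $\F_2$ needs $1/\eps^{13.239\ldots+o(1)}$ queries. Fox, Lov\'asz, and Sauermann~\cite{FLS} proved polynomial bounds for all $k$-cycles. Thus, over a fixed finite field, no single equation is hard.

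For systems, the polynomial method gives information when there are fewer than twice as many forms as variables (see Gijswijt~\cite{Gijswijt}). Beyond this range we know of no published super-polynomial lower bound for a fixed system over a fixed finite field. Behrend's construction does not apply directly, since it relies on convexity in the integers. In the different setting of ordered binary matrices, a counterexample to polynomial removal was announced recently~\cite{OpenAI}. We do not use it.

\subsection{Our Contribution}

We show that once the number of forms exceeds the number of variables by a sufficiently large constant factor, almost every system is hard.

\begin{theorem}\label{thm:random}
There is an absolute constant $K_0$ such that the following holds for every fixed $K\ge K_0$. Let $\calL$ consist of $k=\lfloor K\rho\rfloor$ independent uniform vectors of $\F_2^\rho$. With probability tending to $1$ as $\rho\to\infty$, $\calL$ is a system, and testing $\calL$-freeness is hard in both the one-function and the multiple-function variants.
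\end{theorem}

The probability here concerns only the choice of $\calL$. Once chosen, $\calL$ is fixed while $\eps$ tends to $0$. The theorem is derived from the following criterion.

\begin{definition}\label{def:thick}
A system $\calL$ is {\em $T$-thick} if there is a surjective linear map $\pi:V\to\F_2^T$ such that
\begin{enumerate}
\item $\pi(L_i)\ne0$ for every $i$, and
\item for every nonzero $u\in\F_2^T$, the vectors $L_i$ with $\pi(L_i)=u$ span $\pi^{-1}(\{0,u\})$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{thm:thick}
If $\calL$ is $T$-thick for some $T\ge192$, then the multiple-function variant of testing $\calL$-freeness is hard.
\end{theorem}

Random systems have no short linear relations, and so we obtain the following.

\begin{corollary}\label{cor:girth}
For every $g$ there is a system $\calL$ in which every $g$ forms are linearly independent, and for which testing $\calL$-freeness of a single function is hard. In particular, there is no $C$ such that, for all small $\eps$, every function that is $\eps$-far from $\calL$-freeness has at least an $\eps^C$-fraction of all substitutions as copies.
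\end{corollary}

Hence the easily testable systems cannot be characterized by excluding finitely many subsystems. Our results do not amount to a full classification. The constant $K_0=2^{194}$ is far from the value $2$ at which the polynomial method stops, and we say nothing about systems such as four-term progressions, which lie exactly at that value.

Let us describe the proof. We think of the $i$th form as a player who sees only $x(L_i)$. Each player restricts her vector to a dense set, and the goal is to force a great deal of structure on the substitutions that survive. The resource we track is a random value that two groups of players can both compute and that is hidden from everybody else. There are two ways to use such values.
\begin{itemize}
\item They can be passed on to further players. This uses a quadratic inequality, as in Behrend's construction.
\item They can be used to fix $x$ on a subspace of $V$ that has two disjoint spanning sets of forms. Here the two sets pull $x$ in opposite directions, with strengths that depend on the hidden values.
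\end{itemize}
Once $x$ is fixed on a subspace, forms that are congruent modulo this subspace carry the same information, and this creates new shared values. We arrange that more values are created than are spent. Each operation loses only a constant factor in density, however long the values are. After many rounds, the shared values are long enough to encode a Ruzsa--Szemer\'edi graph~\cite{RSz} under a secret labelling, at a negligible loss in density.

Two ingredients are borrowed. The passage from inequalities to dense sets, through sequences with prescribed frequencies, is the usual way of applying a combinatorial degeneration~\cite{Strassen,CW}; it also underlies~\cite{KSS}. The treatment of two-sided error is in the spirit of~\cite{AS}.

\subsection{Outline}
In Section~\ref{sec:prelim} we relate the two variants of the problem, define frames, and show that frames imply lower bounds. In Section~\ref{sec:construction} we construct frames for thick systems and prove Theorem~\ref{thm:thick}. In Section~\ref{sec:random} we prove Theorem~\ref{thm:random} and Corollary~\ref{cor:girth}.

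\section{Testing $\calL$-Freeness of Boolean Functions}\label{sec:prelim}

A tuple $(f_1,\ldots,f_k)$ of Boolean functions on $\F_2^n$ is $\eps$-far from $\calL$-freeness if at least $\eps2^n$ values in total must be changed to destroy all copies. Clearly, it suffices to consider changes from $1$ to $0$.

\subsection{Multiple-function vs. One-function}

An {\em endomorphism} of $\calL$ is a linear map $V\to V$ that maps $\{L_1,\ldots,L_k\}$ into itself. The system is a {\em core} if all its endomorphisms are invertible.

\begin{lemma}\label{lem:core}
If $\calL$ is a core and the multiple-function variant is hard, then so is the one-function variant.
\end{lemma}

\begin{proof}
Given $f_1,\ldots,f_k$, define $f$ on $V\times\F_2^n$ by $f(L_i,y)=f_i(y)$, and let $f$ vanish elsewhere. A query to $f$ costs at most one query to the tuple.

Let $(\varphi,x)$ be a copy in $f$, where $\varphi:V\to V$ and $x:V\to\F_2^n$. Then $\varphi$ is an endomorphism, hence invertible, and $x\circ\varphi^{-1}$ is a copy in the tuple. So $f$ is free whenever the tuple is. Conversely, each copy $x$ in the tuple gives the copy $(\mathrm{id},x)$ in $f$. So if the tuple is $\eps$-far from freeness, then $f$ is $2^{-\rho}\eps$-far.
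\end{proof}

\subsection{Frames}

Our lower bounds come from dense sets in which every copy carries three labels. Three of the players see two labels each, and every player is almost ignorant of some label.

\begin{definition}\label{def:frame}
Let $X_1,\ldots,X_k\subseteq\F_2^n$, and let $\calC$ be the set of all linear maps $x:V\to\F_2^n$ with $x(L_i)\in X_i$ for every $i$. These sets form a {\em $(\kappa,Z)$-frame} if there are a set $\calZ$ of size $Z$, maps $z_1,z_2,z_3:\calC\to\calZ$, distinct indices $i_1,i_2,i_3$, and a probability distribution $\mu$ on $\calC$ with the following properties.
\begin{enumerate}
\item For $j=1,2,3$, the two labels of $x\in\calC$ other than $z_j(x)$ are determined by $x(L_{i_j})$.
\item For every $i$ there is $j(i)\in\{1,2,3\}$, with $j(i_j)=j$, such that for all $\xi\in\F_2^n$ and $\zeta\in\calZ$,
\[
\mu\big(x(L_i)=\xi,\ z_{j(i)}(x)=\zeta\big)\le\frac{\kappa}{2^nZ}.
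\]
\end{enumerate}
\end{definition}

Summing the last inequality over $\zeta$ or over $\xi$ gives
\begin{equation}\label{eq:marginals}
\mu(x(L_i)=\xi)\le\kappa/2^n\qquad\text{and}\qquad\mu(z_j(x)=\zeta)\le\kappa/Z
\end{equation}
for all $i$ and $j$.

\begin{lemma}\label{lem:frame}
Let $C\ge10$, and let $\kappa$ be sufficiently large in terms of $C$ and $k$. If $\calL$ has a $(\kappa,Z)$-frame with $Z\ge\kappa^C$, then every tester for the multiple-function variant with distance $\kappa^{-3}$ makes more than $\kappa^{C/25}$ queries on inputs of the dimension of the frame.
\end{lemma}

\begin{proof}
Put $m=\lfloor\kappa^{C/3}\rfloor$. By~\cite{RSz,Behrend}, there is a tripartite graph $\Gamma$, each of whose parts is a copy of $[m]$, in which every edge lies in exactly one triangle and which has $\beta m^2$ triangles, where $\beta=m^{-o(1)}$. Thus $1/\kappa\le\beta\le1$. Let $p=\beta/m$ be the probability that three random vertices, one from each part, form a triangle.

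Given maps $\lambda_1,\lambda_2,\lambda_3:\calZ\to[m]$, we define an input as follows. For $i\notin\{i_1,i_2,i_3\}$, let $f_i$ be the indicator of $X_i$. Let $f_{i_j}(\xi)=1$ if $\xi=x(L_{i_j})$ for some $x\in\calC$ and the two vertices $\lambda_{j'}(z_{j'}(x))$, $j'\ne j$, are adjacent in $\Gamma$. The copies in this input are exactly those $x\in\calC$ whose three vertices $\lambda_j(z_j(x))$ form a triangle. Call them {\em marked}.

\smallskip\noindent{\em Far inputs.}
Choose the $\lambda_j$ uniformly at random, and let $w$ be the $\mu$-measure of the marked maps. Then $\E w=p$. Two maps that differ in all three labels are marked independently. By~\eqref{eq:marginals}, two independent samples from $\mu$ share a label with probability at most $3\kappa/Z$. Hence $\mathrm{Var}(w)\le3\kappa p/Z=o(p^2)$, and $w\ge p/2$ with probability $1-o(1)$.

Let $w_i(\xi)$ be the measure of the marked maps with $x(L_i)=\xi$. Suppose that $x$ is marked and that $x'$ differs from $x$ in the label $z_{j(i)}$. Then $x'$ is marked with conditional probability at most $1/m$, because an edge of $\Gamma$ lies in only one triangle. Therefore
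\[
\E\sum_\xi w_i(\xi)^2\le p\Big(\frac{\kappa}{2^nm}+\frac{\kappa}{2^nZ}\Big)\le\frac{2p\kappa}{2^nm}.
\]
With probability at least $0.98$ we thus have both $w\ge p/2$ and $\sum_{i,\xi}w_i(\xi)^2\le200kp\kappa/(2^nm)$. Assume this, and let $D$ be a set of pairs $(i,\xi)$ whose deletion destroys all copies. By the Cauchy--Schwarz inequality,
\[
\frac{p^2}4\le\Big(\sum_{(i,\xi)\in D}w_i(\xi)\Big)^2\le|D|\cdot\frac{200kp\kappa}{2^nm}.
\]
So $|D|\ge\beta2^n/(800k\kappa)\ge\kappa^{-3}2^n$, and the input is $\kappa^{-3}$-far from freeness.

\smallskip\noindent{\em Free inputs.}
Let $s=\lfloor m^{1/4}\rfloor$, and let $\lambda_j$ be the composition of a uniformly random map $g_j:\calZ\to[s]$ with a uniformly random map $[s]\to[m]$. The images of the three maps span a triangle of $\Gamma$ with probability at most $s^3p=o(1)$. Otherwise, the input is free.

\smallskip\noindent{\em Indistinguishability.}
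A tester with $q$ queries can be simulated by adaptively reading at most $2q$ values of the $\lambda_j$. In the first distribution, every new value that is read is uniform and independent of the earlier ones. The same holds in the second distribution until some $g_j$ takes the same value at two of the points read. This happens with probability at most $(2q)^2/s$, which is $o(1)$ for $q\le\kappa^{C/25}$. So the acceptance probabilities under the two distributions differ by $o(1)$, whereas for a correct tester they differ by at least $0.3$.
\end{proof}

\section{Frames for Thick Systems}\label{sec:construction}

In this section we prove the following.

\begin{proposition}\label{prop:frames}
Let $\calL$ be $T$-thick with $T\ge192$. For every $C$ there is $\kappa_1>1$ such that, for every sufficiently large integer power $\kappa$ of $\kappa_1$, the system $\calL$ has a $(\kappa,Z)$-frame with $Z\ge\kappa^C$.
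\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:thick} from Proposition~\ref{prop:frames}]
Fix $C\ge10$. Given a small $\eps$, let $\kappa$ be the largest power of $\kappa_1$ with $\kappa^{-3}\ge\eps$. By Lemma~\ref{lem:frame}, testing with distance $\eps$ requires more than $\kappa^{C/25}\ge1/\eps^{C/100}$ queries. Since $C$ is arbitrary, the problem is hard.
\end{proof}

Fix a map $\pi$ as in Definition~\ref{def:thick}, and write $E=\F_2^T$. We call the indices $i\in[k]$ {\em players}. For a nonzero $u\in E$, {\em team $u$} is the set of players $i$ with $\pi(L_i)=u$. Every player belongs to a team, and every team is nonempty.

Let $n\ge7$ and $M=2^n$. Let $\F$ be the field of order $M$, with a basis $1,\theta,\ldots,\theta^{n-1}$ over $\F_2$. The element $\sum_{s=1}^n\sigma_s\theta^{s-1}$ has {\em digits} $\sigma_1,\ldots,\sigma_n$, and we identify it with the integer $\sum_s\sigma_s2^{n-s}\in[0,M)$. We will always say when integer arithmetic is meant.

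A {\em block} is an $\F_2$-linear map $V\to\F$. Let $\Omega_\ell$ be the set of all $\ell$-tuples of blocks. The {\em view} of player $i$ in $x\in\Omega_\ell$ is $x(L_i)\in\F^\ell$. If a block vanishes on $\ker\pi$, then we also regard it as a linear map on $E$.

\subsection{Certified Sets and States}

\begin{definition}
A set $S\subseteq\Omega_\ell$ is {\em certified} if there are functions $\phi_1,\ldots,\phi_k:\F^\ell\to\mathbb{R}$ such that $\sum_i\phi_i(x(L_i))\ge0$ for all $x\in\Omega_\ell$, with equality exactly when $x\in S$.
\end{definition}

A function on a set $S$ is {\em known} to a player if it is determined by her view. It is {\em additive} if it is a sum of real functions, each of which is known to some player.

\begin{lemma}\label{lem:lex}
If $S$ is certified and $\psi$ is a nonnegative additive function on $S$, then the zero set of $\psi$ in $S$ is certified.
\end{lemma}

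\begin{proof}
Extend the summands of $\psi$ arbitrarily to all views, and add a large multiple of the certificate of $S$. As $\Omega_\ell$ is finite, a sufficiently large multiple makes the sum positive outside $S$.
\end{proof}

In particular, we may impose any condition that is known to a single player. Also, if $S$ is certified, then so is $S\times\Omega_{\ell'}$.

\begin{definition}\label{def:state}
A {\em state} consists of nonempty sets $S\subseteq I\subseteq\Omega_\ell$, where $S$ is certified, and of a {\em stock} of functions $I\to\F$, called {\em variables}. Each variable has a set of teams, called its {\em owners}. For every player $i$ there is a set of blocks on which her view is identically zero on $I$, and the rest of her view is called her {\em reduced view}. We require the following of every player.
\begin{enumerate}
\item[(a)] On $I$, she knows every variable that her team owns.
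\item[(b)] For a uniform $x\in I$, the coordinates of her reduced view and the variables that her team does not own are independent and uniform in $\F$.
\end{enumerate}
The {\em density} of the state is $|S|/|I|$. A variable with exactly two owners is a {\em link} between them.
\end{definition}

The set $I$ has exact independence properties, while $S$ is the part of it that we can certify. We first pay for a bounded supply of links.

\begin{lemma}\label{lem:seed}
For every list of $s_0$ pairs of distinct teams, there is a state of density $1$, on $s_0$ blocks, whose stock consists of one link for each pair in the list.
\end{lemma}

\begin{proof}
For a pair $\{\alpha,\beta\}$, take a block $x$ and require that $x(L_i)=0$ for all players $i$ of team $\alpha+\beta$. By thickness, this says that $x$ is a linear map on $E$ with $x(\alpha+\beta)=0$. Take $x(\alpha)=x(\beta)$ as the link, and omit this block from the reduced views of team $\alpha+\beta$. For $w\notin\{0,\alpha,\beta,\alpha+\beta\}$, the vectors $w$ and $\alpha$ are independent modulo $\alpha+\beta$, so $x(w)$ and $x(\alpha)$ are independent and uniform. Let $S=I$ be the product of these sets over all pairs in the list.
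\end{proof}

These are the only blocks that will ever be omitted from a reduced view.

\subsection{Spreading a Variable}

\begin{lemma}\label{lem:spread}
Suppose that the stock contains a variable $y$ whose owners include two distinct teams $\alpha,\beta$ but not the team $\gamma$, a link $e$ between $\alpha$ and $\gamma$, and a link $f$ between $\beta$ and $\gamma$. Then there is a state on the same blocks, of at least half the density, whose stock is obtained by removing $e$ and $f$ and adding $\gamma$ to the owners of $y$.
\end{lemma}

\begin{proof}
All arithmetic in this proof is on integers. For constants $r_0,r_1,r_2$, let $\bar y,\bar e,\bar f\in[0,M)$ be the residues of $y+r_0$, $e+r_1$, $f+r_2$ modulo $M$. Put
\[
I'=\{x\in I:\bar y\equiv\bar f-\bar e\pmod M\},\qquad S'=\{x\in S:\bar y=\bar f-\bar e\}.
\]
Any two of the three variables have a common owner. So $(\bar y+\bar e-\bar f)^2$ is additive, and $S'$ is certified by Lemma~\ref{lem:lex}.

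On $I'$, team $\gamma$ knows $y$, which gives (a). To check (b), fix a player. Choose one of $y,e,f$ that her team does not own: take $y$ for team $\gamma$, take $f$ for team $\alpha$, and take $e$ for any other team. Condition on her view and on all the other variables that her team does not own. This determines two of $y,e,f$, and leaves the chosen one uniform. So the event $I'$ has conditional probability exactly $1/M$. The chosen variable is either removed or becomes owned by her team, and hence (b) holds on $I'$. Moreover, $|I'|=|I|/M$.

Finally, choose $r_0,r_1,r_2$ uniformly. Every $x\in S$ belongs to $S'$ with probability $\binom{M+1}2/M^3\ge1/(2M)$. So for some choice, $|S'|\ge|S|/(2M)$.
\end{proof}

\subsection{Fixing a Block on a Subspace}

Let $U\le E$ have dimension $4$. Identify it with $\F_2^4$, let $A(U)$ be the set of the four vectors of weight $1$, and let $B(U)$ be the set of the four vectors of weight $3$. Both are bases of $U$. Let $h_0$ be the parity functional, which equals $1$ on $A(U)\cup B(U)$, and extend it to a basis $h_0,h_1,h_2,h_3$ of the dual of $U$. For $u\in U$, put
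\[
P_u=\sum_{l=0}^3h_l(u)\theta^l\in\F .
\]
The map $u\mapsto P_u$ is linear and injective. We say that a block $x$ is {\em pinned to $\sigma\in\F$ on $U$} if $x(v)=P_{\pi(v)}\sigma$ for all $v\in\pi^{-1}(U)$. Such a block vanishes on $\ker\pi$. If $w\in U$ is nonzero, then the players of team $w$ see the value $P_w\sigma$, which is a bijective function of $\sigma$.

The following lemma is the heart of the construction. A block can be pinned to the difference of two integers, even though each of the players who enforce this uses only one of them.

\begin{lemma}\label{lem:pin}
Let $S$ be certified, and let $a,b:S\to[0,M)$ be integer-valued functions such that $\sigma=b-a$ is always a nonnegative multiple of $8$. Suppose that the teams in $A(U)$ know $a$, that the teams in $B(U)$ know $b$, and that some player knows both. Then the set of pairs $(x,x')$, where $x\in S$ and $x'$ is a block pinned to $\sigma(x)$ on $U$, is certified.
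\end{lemma}

\begin{proof}
Let $F=\pi^{-1}(U)$. The last three digits of $\sigma$ vanish, so the multiplication of $\sigma$ by $P_u$ involves no reduction in $\F$. Put $\sigma_s=0$ for $s\le0$. Then $x'$ is pinned if and only if, for every $s\in[n]$ and $v\in F$,
\begin{equation}\label{eq:digit}
\text{the $s$th digit of $x'(v)$ equals }\sum_{l=0}^3h_l(\pi(v))\sigma_{s-l}.
\end{equation}
We start from $S\times\Omega_1$ and impose~\eqref{eq:digit} for $s=1,\ldots,n$ in turn.

Suppose that the set on which it holds for all digits before the $s$th is certified, and work on this set. Since $h_0=1$ on $A(U)\cup B(U)$, every player in these teams can recover $\sigma_1,\ldots,\sigma_{s-1}$ successively from her view of $x'$. Define two linear functionals on $F$ by
\[
\xi_0(v)=\sum_{l=1}^3h_l(\pi(v))\sigma_{s-l},\qquad\xi_1(v)=\xi_0(v)+h_0(\pi(v)),
\]
and let $\xi$ be the $s$th digit of $x'$, restricted to $F$. We have to enforce $\xi=\xi_{\sigma_s}$.

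Let $N_A$ be the number of players $i$ in the teams of $A(U)$ with $\xi(L_i)\ne\xi_0(L_i)$. Let $N_B$ be the number of players $i$ in the teams of $B(U)$ with $\xi(L_i)\ne\xi_1(L_i)$. By thickness, the forms of either group of players span $F$. Hence $N_A=0$ exactly when $\xi=\xi_0$, and $N_B=0$ exactly when $\xi=\xi_1$. Define the integers
\[
\tau=\sum_{l<s}\sigma_l2^{n-l}+2^{n-s},\qquad w_A=(k+1)^{2(a+\tau)-1},\qquad w_B=(k+1)^{2b}.
\]
The players in the teams of $A(U)$ know $w_A$, and those in the teams of $B(U)$ know $w_B$. So $\Psi=w_AN_A+w_BN_B$ is additive.

If $\sigma_s=1$, then $b-a\ge\tau$, and so $w_B>kw_A$. In this case $\Psi\le kw_A$ for $\xi=\xi_1$, whereas $\Psi\ge w_B$ for every other $\xi$. If $\sigma_s=0$, then $b-a\le\tau-1$, and so $w_A>kw_B$. In this case $\Psi\le kw_B$ for $\xi=\xi_0$, whereas $\Psi\ge w_A$ for every other $\xi$. Thus $\xi_{\sigma_s}$ is the unique minimizer of $\Psi$.

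The minimum value is a function of $a$ and $b$, so it is known to the player who knows both. Subtracting it from $\Psi$ gives a nonnegative additive function that vanishes exactly when $\xi=\xi_{\sigma_s}$. Lemma~\ref{lem:lex} completes the induction.
\end{proof}

\subsection{Producing Links}

Since $T\ge192=80+16\cdot7$, we can choose vectors $v_1,\ldots,v_{80}\in E$ and $4$-dimensional subspaces $U_j,U_j'\le E$, for $j\in[16]$, with two properties. First, $U_j\cap U'_j=\{0,u_j\}$ for a nonzero vector $u_j$. Second, the sum of the lines spanned by the $v_l$ and of the spaces $U_j+U_j'$ is direct. Let $H=\{v_1,\ldots,v_{80}\}$.

\begin{lemma}\label{lem:produce}
Suppose that the stock contains four variables $a,b,a',b'$ whose sets of owners are, respectively,
\[
H\cup\bigcup_jA(U_j),\quad H\cup\bigcup_jB(U_j),\quad H\cup\bigcup_jA(U'_j),\quad H\cup\bigcup_jB(U'_j).
\]
Then there is a state with $32$ more blocks, of at least $1/256$ times the density, whose stock is obtained by removing these four variables and adding a link between $v_l$ and $v_l+u_j$ for every $l\in[80]$ and $j\in[16]$.
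\end{lemma}

\begin{proof}
Add an integer constant modulo $M$ to each of the four variables. This preserves the definition of a state. Let $\sigma$ and $\sigma'$ be the residues modulo $M$ of the integers $b-a$ and $b'-a'$. Let $I'$ consist of all extensions of elements of $I$ by blocks $x_j,x'_j$, for $j\in[16]$, such that $x_j$ is pinned to $\sigma$ on $U_j$ and $x'_j$ is pinned to $\sigma'$ on $U'_j$. Every element of $I$ has the same number of extensions.

Let $S_0$ be the subset of $S$ on which the integers $b-a$ and $b'-a'$ are nonnegative multiples of $8$. Team $v_1$ knows this condition, so $S_0$ is certified. For uniformly random constants, each element of $S$ lies in $S_0$ with probability at least $1/16^2$. Fix constants for which $|S_0|\ge|S|/256$. Let $S'\subseteq I'$ consist of the extensions of the elements of $S_0$. It is certified, by $32$ applications of Lemma~\ref{lem:pin}, and it has the required density.

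Choose distinct nonzero elements $\alpha_1,\ldots,\alpha_{80}\in\F$. The new links are
\[
y_{jl}=x_j(v_l+u_j)+\alpha_l\,x'_j(v_l+u_j),
\]
with arithmetic in $\F$. Team $v_l+u_j$ sees both terms. Team $v_l$ sees $x_j(v_l)$ and $x'_j(v_l)$. It also knows $\sigma$ and $\sigma'$, and hence $x_j(u_j)$ and $x'_j(u_j)$. This proves (a).

To prove (b), fix a player, and let $w$ be her team. The vector $w$ lies in at most one of the spaces $U_j$. If it lies in one, then it does not own both $a$ and $b$, and her view of that block is $P_w\sigma$. The same holds for the spaces $U'_j$, with $a',b'$ and $\sigma'$. Therefore the following are independent and uniform:
\begin{itemize}
\item her old reduced view;
\item the old variables that remain in the stock and that $w$ does not own;
\item those views $x_j(w)$ for which $w\in U_j$, and those views $x'_j(w)$ for which $w\in U'_j$.
\end{itemize}
All of these are functions of the old blocks.

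Now condition on the old blocks. The pairs $(x_j,x'_j)$ are then independent. It remains to show, for each $j$, that the following are independent and uniform: the value $x_j(w)$ if $w\notin U_j$, the value $x'_j(w)$ if $w\notin U'_j$, and the links $y_{jl}$ with $w\notin\{v_l,v_l+u_j\}$.

Up to a fixed translation, $x_j$ and $x'_j$ are independent uniform linear maps $E/U_j\to\F$ and $E/U'_j\to\F$. So it suffices to show that the corresponding vectors $(w,0)$, $(0,w)$, and $(v_l,\alpha_lv_l)$ are linearly independent over $\F$ in $\big((E/U_j)\oplus(E/U'_j)\big)\otimes\F$. A dependency would give scalars $\lambda_l$, not all zero and supported on the indices $l$ with $w\notin\{v_l,v_l+u_j\}$, and scalars $c,c'$, such that
\[
\sum_l\lambda_lv_l\equiv cw\pmod{U_j\otimes\F},\qquad\sum_l\alpha_l\lambda_lv_l\equiv c'w\pmod{U'_j\otimes\F}.
\]
Let $J$ be the support of $\lambda$. The $v_l$ are independent modulo either subspace, so $c$ and $c'$ are nonzero. As $w$ has coordinates in $\F_2$, we get $\lambda_l=c$ and $\alpha_l\lambda_l=c'$ for all $l\in J$. Moreover, $w$ is congruent to $\sum_{l\in J}v_l$ modulo both $U_j$ and $U'_j$. Since the $\alpha_l$ are distinct, $J$ consists of a single index $l$. Then $w\in v_l+(U_j\cap U'_j)=\{v_l,v_l+u_j\}$, a contradiction.
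\end{proof}

We can now compare production with consumption.

\begin{lemma}\label{lem:growth}
There is a constant $C_0$, depending only on $T$, such that for every $n\ge7$ and $R\ge1$ there is a state of density at least $2^{-C_0R}$ whose stock contains at least $R$ links between every two distinct teams, and in which every reduced view omits at most $C_0$ blocks.
\end{lemma}

\begin{proof}
Each of the four variables required by Lemma~\ref{lem:produce} has $80+16\cdot4=144$ owners. To obtain one of them, start from a link between $v_1$ and $v_2$, and apply Lemma~\ref{lem:spread} with $\alpha=v_1$ and $\beta=v_2$ once for each of the other $142$ owners. This uses $1+2\cdot142=285$ links. Preparing all four variables and then applying Lemma~\ref{lem:produce} is called a {\em step}. A step
\[
\text{consumes }4\cdot285=1140\text{ links and produces }80\cdot16=1280\text{ links.}
\]
It decreases the density by a factor of at most $2^{4\cdot142+8}$.

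The image of our configuration of vectors and subspaces under any $g\in GL(E)$ is again such a configuration. A {\em round} consists of one step for each $g\in GL(E)$, applied to the image under $g$. The group $GL(E)$ acts transitively on pairs of distinct nonzero vectors. So a round consumes the same number $c_0$ of links between every two teams, and it produces the same number $c_1$ of them. Here $c_1>c_0$, because $1280>1140$.

Use Lemma~\ref{lem:seed} to create $c_0$ links between every two teams, and perform $R$ rounds. The links needed by a round are always available, and each round increases the number of links between every two teams by at least one.
\end{proof}

\subsection{From States to Frames}

\begin{proof}[Proof of Proposition~\ref{prop:frames}]
Apply Lemma~\ref{lem:growth} with $R=n$, where $n\ge\max\{7,4C_0C\}$. Let $\ell$ be the number of blocks. Choose three distinct teams and a player $i_1,i_2,i_3$ from each. Let $z_j\in\F^n$ be the concatenation of $n$ links between the teams of the two chosen players other than $i_j$.

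Every player $i$ has an index $j(i)$ such that her team owns none of the links in $z_{j(i)}$, and we may take $j(i_j)=j$. Let $\nu$ be the uniform distribution on $S$. By (b) and Lemma~\ref{lem:growth}, every value of the pair $(x(L_i),z_{j(i)}(x))$ has $\nu$-probability at most $2^{c}\cdot2^{-\ell n-n^2}$, where $c=2C_0n$. Hence this pair has entropy at least $\ell n+n^2-c$.

Let $N$ be a large multiple of $|S|$. Let $X_i\subseteq(\F^\ell)^N$ be the set of sequences whose empirical distribution is exactly the distribution of $x(L_i)$ under $\nu$. We regard $X_i$ as a subset of $\F_2^{\ell nN}$. A linear map from $V$ to this space is a sequence $(x^1,\ldots,x^N)$ of elements of $\Omega_\ell$. Suppose that it belongs to the set $\calC$ of Definition~\ref{def:frame}. If $\phi_1,\ldots,\phi_k$ certify $S$, then
\[
\sum_{t=1}^N\sum_i\phi_i(x^t(L_i))=N\sum_i\E_{x\sim\nu}\,\phi_i(x(L_i))=0.
\]
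Each inner sum on the left is nonnegative, so every $x^t$ lies in $S$. We may therefore apply $z_1,z_2,z_3$ to each term of the sequence. This gives three labels in a set of size $Z=2^{n^2N}$, and by (a) they satisfy Item~1 of Definition~\ref{def:frame}.

Let $\mu$ be uniform on the sequences in which every element of $S$ occurs exactly $N/|S|$ times. These belong to $\calC$. By symmetry under permutations of $[N]$, the view of player $i$ together with the label $z_{j(i)}$ is uniformly distributed over all sequences of pairs with a certain empirical distribution, namely that of $(x(L_i),z_{j(i)}(x))$ under $\nu$. By Stirling's formula, the number of such sequences is at least
\[
2^{N(\ell n+n^2-c)-O(\log N)}\ge2^{N(\ell n+n^2-2c)}
\]
for large $N$. So Item~2 holds with $\kappa=2^{2cN}$. Finally, $Z=\kappa^{n/(4C_0)}\ge\kappa^C$, and $\kappa$ ranges over all sufficiently large powers of $\kappa_1=2^{2c|S|}$.
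\end{proof}

\section{Random Systems}\label{sec:random}

Fix $K\ge K_0=2^{194}$, and let $T\ge192$ be the integer with $2^{T+2}\le K<2^{T+3}$. Let $L_1,\ldots,L_k$ be independent uniform vectors of $V=\F_2^\rho$, where $k=\lfloor K\rho\rfloor$. We say that an event is {\em likely} if its probability tends to $1$ as $\rho\to\infty$.

\begin{lemma}\label{lem:basic}
There is $\gamma=\gamma(K)>0$ such that the following are likely.
\begin{enumerate}
\item Any set of at most $\gamma\rho$ of the vectors is linearly independent.
\item Every hyperplane of $V$ misses at least $k/4$ of the vectors.
\item No linear functional equals $1$ on all the vectors.
\end{enumerate}
In particular, it is likely that $\calL$ is a system.
\end{lemma}

\begin{proof}
By union bounds, the three failure probabilities are at most $2^{-\rho}\sum_{s\le\gamma\rho}\binom ks$, $2^\rho e^{-k/8}$, and $2^{\rho-k}$, respectively. The second estimate uses Hoeffding's inequality. All three tend to $0$ if $\gamma$ is small enough.
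\end{proof}

\begin{lemma}\label{lem:randomthick}
It is likely that $\calL$ is $T$-thick.
\end{lemma}

\begin{proof}
Put $q=2^{-T}$, so that $4\rho-1\le kq\le8\rho$. Call a subspace $W$ of codimension $T$ {\em good} if the quotient map $V\to V/W$ satisfies Definition~\ref{def:thick}. Let $Y$ be the number of good subspaces, and let $G$ be the number of all subspaces of codimension $T$.

A fixed $W$ contains none of the vectors with probability $(1-q)^k$. Condition on this event. Suppose that the vectors in some coset $v+W\ne W$ fail to span $W+\langle v\rangle$. Then they all lie in a hyperplane of $W+\langle v\rangle$ other than $W$, and such a hyperplane misses half of the coset. So the conditional probability that $W$ is not good is at most
\[
2^T\cdot2^\rho\cdot(1-q/2)^k\le2^{T+\rho}e^{1-2\rho}=o(1).
\]
Thus $\E Y=(1-o(1))G(1-q)^k$.

Now let $W,W'$ be two such subspaces whose annihilators intersect in dimension $j$. Both avoid all the vectors with probability
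\[
(1-2q+2^jq^2)^k=(1-q)^{2k}\Big(1+\frac{(2^j-1)q^2}{(1-q)^2}\Big)^k\le(1-q)^{2k}\exp\big(9\rho(2^j-1)q\big).
\]
For $j\ge1$, the fraction of pairs $(W,W')$ with this value of $j$ is $O_T(2^{-j\rho})$. The ratio $(2^j-1)/j$ is increasing and $9<T\ln2$, so $9(2^j-1)q<j\ln2$ for all $1\le j\le T$. Hence the pairs with $j\ge1$ contribute $o(G^2(1-q)^{2k})$ to $\E Y^2$. It follows that $\E Y^2\le(1+o(1))(\E Y)^2$, and by Chebyshev's inequality it is likely that $Y>0$.
\end{proof}

\begin{lemma}\label{lem:randomcore}
It is likely that $\calL$ is a core.
\end{lemma}

\begin{proof}
If $\calL$ has a singular endomorphism, then some power $\varphi$ of it is a projection onto a proper subspace $V_0$, and is also an endomorphism. Let $s=\dim V_0$, and assume the conclusions of Lemma~\ref{lem:basic}.

Suppose that $s+1\le\gamma\rho$. Then the vectors $L_i$ that lie in $V_0$ are linearly independent, so some functional on $V_0$ equals $1$ on all of them. Composing it with $\varphi$ contradicts Item~3 of Lemma~\ref{lem:basic}.

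For $s>\gamma\rho-1$ we use a union bound. There are at most $2^{2s\rho}$ projections of rank $s$. Fix one of them, and condition on which vectors lie in its image $V_0$ and on their values. By Item~2 of Lemma~\ref{lem:basic}, we need only consider the case where at least $k/4$ vectors lie outside $V_0$. Their images under $\varphi$ are independent and uniform in $V_0$, and each has to equal one of at most $k$ given vectors. The total probability is therefore at most
\[
\sum_{\gamma\rho-1<s<\rho}2^{2s\rho}(k2^{-s})^{k/4}=o(1).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:random}]
By Lemmas~\ref{lem:basic}, \ref{lem:randomthick} and~\ref{lem:randomcore}, it is likely that $\calL$ is a $T$-thick core. Theorem~\ref{thm:thick} gives the multiple-function variant, and Lemma~\ref{lem:core} then gives the one-function variant.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:girth}]
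Take $\rho\ge g/\gamma$ large, and choose a system that satisfies both Theorem~\ref{thm:random} and Lemma~\ref{lem:basic}. If every $\eps$-far function had an $\eps^C$-fraction of all substitutions as copies, then checking $O(1/\eps^C)$ random substitutions would give a tester with polynomially many queries.
\end{proof}

\end{document}
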